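\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\demph}[1]{\textbf{\textup{#1}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}

\title{The probability that a biased operator is nilpotent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Fill an $n\times n$ matrix with independent random elements of a field of order $q$. If they are uniform, the matrix is nilpotent with probability $q^{-n}$. We prove that the probability is $(1+O(e^{-cn}))q^{-n}$ for every distribution of the entries not confined to a coset of a proper additive subgroup. More generally, every property invariant under similarity has asymptotically the same probability as in the uniform case, even when that probability is as small as $\exp(-n^{2-\varepsilon})$. The proof uses linear algebra, Shannon entropy and finite Fourier analysis.
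\end{abstract}

\section{Introduction}

A uniformly random operator on $\F_q^n$ is nilpotent with probability $q^{-n}$. This paper shows that uniformity has very little to do with it. Let the entries of the matrix be independent, with any fixed distribution not confined to a coset of a proper additive subgroup. (For prime $q$, this just says that they are not constant.) Then the probability of nilpotence is
\[
\bigl(1+O(e^{-cn})\bigr)q^{-n}
\]
for some $c>0$. For instance, for each prime $p$, the number of $n\times n$ matrices of zeros and ones that are nilpotent modulo $p$ is asymptotic to $2^{n^2}/p^n$. The same method handles every prescribed characteristic polynomial, and every similarity class that is not extremely small. Theorem~\ref{thm:main} gives the precise statement.

The uniform result was published by Fine and Herstein~\cite{FH} in 1958. In 1961, Reiner~\cite{Re} and Gerstenhaber~\cite{Ge} counted the matrices with any given characteristic polynomial. Leinster~\cite{Le} later derived the Fine--Herstein formula from a bijection between operators and pairs consisting of a nilpotent and a vector. His bijection was extended to pairs of maps by Chen, Im, Khovanov, Lillja and Rugo~\cite{CIKLR}, and to cyclic quivers by Holmes and Im~\cite{HI}. All these counts concern the uniform distribution.

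For other distributions, Charlap, Rees and Robbins~\cite{CRR} found the limiting probability of invertibility, and Maples~\cite{Ma} obtained exponential error terms. Luh, Meehan and Nguyen~\cite{LMN} treated divisibility of the characteristic polynomial by a fixed irreducible, and Eberhard~\cite{Eb} bounded correlations between eigenvalues. Cheong and Yu~\cite{CY}, and Shen~\cite{Sh} for sparse matrices, determined the limiting rational canonical form at finitely many fixed irreducibles. These results, the closest we know to ours, look at a few eigenvalues at a time. Nilpotence is a condition on all $n$ of them, and is exponentially rare.

Here is the idea. Suppose that we know a matrix only up to similarity, and ask where its standard basis vectors are. Now add a new row and column. The new column is a random combination of the old basis vectors, so it is harder to locate than they are, unless they are already almost impossible to locate. But knowing the new row and column amounts to knowing the new basis vector and its dual. So as the matrix grows, the basis becomes as unpredictable as it can be. We conclude that, up to similarity and a small loss of entropy, the matrix is uniform outside a small corner. The randomness in that corner then pays for the loss.

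Several ingredients are borrowed. Adding one index at a time is the cavity method of statistical physics, and our comparison of a vector with a sum of its copies is in the spirit of entropic sumset theory~\cite{Ta}. Gaining entropy first and applying an $L^2$ estimate afterwards is the strategy of Bourgain and Gamburd~\cite{BG}. The Fourier analysis of invariant functions on finite Lie algebras goes back to Springer (see~\cite{Sp}), and the separation of sparse from dense vectors follows Wood~\cite{Wo}. We take the uniform counts as known.

\section{Background linear algebra}

Fix a field $\F$ of order $q$, a nontrivial additive character $\psi$, and numbers $0<\delta<1$ and $\varepsilon>0$. A random element $\xi$ of $\F$ is \demph{spread} if $|\E\psi(y\xi)|\le\delta$ for all $y\ne0$. This holds for some $\delta<1$ exactly when $\xi$ is not confined to a coset of a proper additive subgroup. A random vector or matrix is \demph{spread} if its entries are independent and spread. They need not be identically distributed.

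Constants depend only on $q$, $\delta$ and $\varepsilon$. The letter $c$ denotes a positive constant that may vary, and $n$ is always large. Put
\[
w=\lceil n^{\min(\varepsilon,1)/9}\rceil,\qquad k=\lfloor n/w\rfloor,\qquad \Lambda=n^2/w^8.
\]
In particular, $\Lambda\ge n$.

By Fourier inversion, a spread element takes each value with probability at most $\alpha=(1+(q-1)\delta)/q<1$. The \demph{weight} $\wt$ of a vector or matrix is its number of nonzero entries. Choose $\eta>0$ so small that for every $s$, at most $\alpha^{-s/2}$ vectors in $\F^s$ have weight at most $\eta s$. Call these vectors \demph{light}.

There is also a constant $\beta<1$ such that if $\xi'$ is an independent copy of a spread element $\xi$, and $y\neq0$, then
\begin{equation}\label{eq:beta}
\E\bigl|\E[\psi(y\xi)\mid\xi+\xi']\bigr|\le\beta,
\qquad
\E\max_x\PP(\xi=x\mid\xi+\xi')\le\beta.
\end{equation}
Indeed, choose possible values $x,x'$ with $\psi(yx)\ne\psi(yx')$. Both remain possible given $\xi+\xi'=x+x'$, so each expectation is less than $1$. Each is also continuous on the compact set of spread distributions.

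We will use the fact that when $a\ge b$, at least a quarter of the linear maps $\F^a\to\F^b$ are surjective.

\begin{lemma}\label{lem:affine}
Let $W$ be an affine subspace of dimension $a$ in $\overline{\F}{}^s$. A spread vector lies in $W$ with probability at most $\alpha^{s-a}$, and $\sum_{v\in W\cap\F^s}\delta^{\wt v}\le(q\alpha)^a$.
\end{lemma}

\begin{proof}
On $W$, some $a$ coordinates determine the others. Condition on these for the first claim, and discard the others for the second.
\end{proof}

For a $j\times m$ matrix $V$, let $x(V)$ be the dimension of the span of the rows $y\in\F^j$ such that $yV$ is light. Then $\rk V\ge j-x(V)$.

\begin{lemma}\label{lem:light}
If $V$ is spread, $j\le2k$ and $m\ge n/2$, then $\PP(x(V)\ge i)\le e^{-cin}$.
\end{lemma}

\begin{proof}
There are at most $q^{ji}$ choices of independent $y_1,\dots,y_i$, and at most $\alpha^{-im/2}$ choices of light values for $y_1V,\dots,y_iV$. By Lemma~\ref{lem:affine}, each occurs with probability at most $\alpha^{im}$. Finally, $j=o(n)$.
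\end{proof}

For an $m\times m$ matrix $T$, let $\gamma(T)$ be its number of invariant factors, or equivalently, the largest dimension of an eigenspace over $\overline\F$. The $\F[t]$-module $X_T$ defined by $T$ is a sum of $\gamma(T)$ cyclic modules, so
\begin{equation}\label{eq:hom}
\dim\Hom_{\F[t]}(M,X_T)\le\gamma(T)\dim M
\end{equation}
for every finite module $M$. Taking $M=X_T$ shows that the similarity class of $T$ has at least $q^{m^2-m\gamma(T)}/4$ elements.

\begin{lemma}\label{lem:gamma}
If $B$ is a spread $m\times m$ matrix and $m\le n$, then $\PP(\gamma(B)\ge i)\le2(2q)^n\alpha^{i^2}$.
\end{lemma}

\begin{proof}
If $\gamma(B)\ge i$, then for some $\lambda$ of degree at most $n$ over $\F$, some $i$ columns of $B-\lambda$ lie in the span of the other $m-i$. There are at most $2q^n$ choices of $\lambda$ and $2^n$ choices of columns. Condition on the other columns and apply Lemma~\ref{lem:affine}.
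\end{proof}

The next two lemmas concern $n\times n$ matrices of low rank.

\begin{lemma}\label{lem:weight}
For $\lambda\in\F$ and $1\le s\le6k$,
\[
\sum_{\rk Y=s}\delta^{\wt(Y+\lambda)}\le3(s+1)n^s(q\sqrt\alpha)^{sn}.
\]
\end{lemma}

\begin{proof}
The summand is a product of one factor for each row. Let $W$ be the row space of $Y$, and let $W_0$ be the span of the light vectors in $W$, of dimension $a$ say. Choose a light basis of $W_0$ and extend it to a basis of $W$ using $s-a$ rows of $Y$.

There are at most $\alpha^{-an/2}$ choices for the light basis and $n^s$ for the positions of these rows. Summing over the values of these rows contributes at most $(q\alpha)^{(s-a)n}$. Now $W$ and $W_0$ are known. By Lemma~\ref{lem:affine}, each remaining row contributes at most
\[
(q\alpha)^a+q^s\delta^{\eta n-1}\le(1+1/n)(q\alpha)^a.
\]
Multiply these bounds and sum over $0\le a\le s$.
\end{proof}

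Write $\chi_Y(T)$ for the average of $\psi(\tr TY')$ over all $Y'$ similar to $Y$.

\begin{lemma}\label{lem:char}
If $\rk(Y-\lambda)=s\ge1$ for some $\lambda\in\F$, then $|\chi_Y(T)|\le q^{-sn+s\gamma(T)+7s^2}$.
\end{lemma}

\begin{proof}
We may assume that $\lambda=0$. By Jordan form, the similarity class of an operator is determined by its rank and the class of its restriction to its image. So the class of $Y$ is a disjoint union of sets
\[
\{Y':\im Y'=V,\ Y'|_V=N\}.
\]
Every $s$-dimensional subspace $V$ occurs, with at most $q^{s^2}$ operators $N$. There are at least $q^{s(n-s)}$ such subspaces, and each set that occurs has at least $q^{s(n-s)}/4$ elements. Hence the class has at least $q^{2s(n-s)}/4$ elements.

By M\"obius inversion on the lattice of subspaces, the condition $\im Y'=V$ can be replaced by the conditions $\im Y'\subseteq U$, for $U\subseteq V$, with coefficients of absolute value at most $q^{s^2/2}$. Put $u=\dim U$. The set $\{Y':\im Y'\subseteq U,\ Y'|_V=N\}$ is empty or a coset of $\Hom(\F^n/V,U)$. So the sum of $\psi(\tr TY')$ over it has absolute value at most $q^{u(n-s)}$, and is zero unless $TU\subseteq V$.

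To count pairs with $TU\subseteq V$, take a basis $v_1,\dots,v_s$ of $V$ beginning with a basis of $U$. Choose the $us$ coefficients expressing $Tv_1,\dots,Tv_u$ in this basis, and choose $v_{u+1},\dots,v_s$. Then $(v_1,\dots,v_u)$ solves a linear system, which has at most $q^{u\gamma(T)}$ solutions by~\eqref{eq:hom}. So there are at most $q^{us+(s-u)n+u\gamma(T)}$ pairs.

Altogether, the sum of $\psi(\tr TY')$ over the class has absolute value at most $(s+1)q^{3s^2/2+sn+s\gamma(T)}$. Divide by the size of the class.
\end{proof}

Last comes a standard application of the Cauchy--Schwarz inequality.

\begin{lemma}\label{lem:bilinear}
Let $\xi$ and $\xi'$ be independent spread vectors, and let $M$ be a matrix of rank $s$. For all complex-valued functions $u$ and $v$,
\[
\bigl|\E\,u(\xi)v(\xi')\psi(\xi^{\mathsf T}M\xi')\bigr|^2\le2e^{-cs}\,\E|u(\xi)|^2\,\E|v(\xi')|^2.
\]
\end{lemma}

\begin{proof}
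Let $\xi''$ be an independent copy of $\xi'$. By Cauchy--Schwarz, the left-hand side is at most
\[
\E|u|^2\cdot\E\bigl[|v(\xi')v(\xi'')|\,\delta^{\wt M(\xi'-\xi'')}\bigr]
\le\E|u|^2\,\E|v|^2\max_y\E\,\delta^{\wt M(\xi'-y)}.
\]
Choose $s$ independent rows of $M$. The corresponding coordinates of $M(\xi'-y)$ form a light vector with probability at most $\alpha^{s/2}$. So the maximum is at most $\alpha^{s/2}+\delta^{\eta s}$.
\end{proof}

\section{Entropy}

We write $H$ for Shannon entropy and $D$ for relative entropy, with logarithms to base $q$. We freely use the chain rules and the data-processing inequality~\cite{CT}. We also need three standard inequalities, for a nonnegative random variable $R$, an event $\mathcal E$, and random variables $X$ and $Y$:
\begin{align}
\E_P\log R&\le D(P\|Q)+\log\E_QR,\label{eq:dv}\\
P(\mathcal E)\log(1/Q(\mathcal E))&\le D(P\|Q)+1,\label{eq:event}\\
H_P(X\mid Y)&\ge-\E_P\log Q(X\mid Y)-D(P\|Q).\label{eq:cross}
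\end{align}
The first follows from Jensen's inequality, the second from the first with $R=1+1_{\mathcal E}/Q(\mathcal E)$, and the third from the chain rule.

Throughout this section, $Q$ is the law of a spread $n\times n$ matrix, and $A$ has \emph{any} law $P$ such that $D(P\|Q)\le\Lambda$. This freedom will later let us condition on very rare events. Let $A_l$ be the leading $l\times l$ submatrix. Given $A_l$, the remaining entries of $A_{l+1}$ have some relative entropy with respect to their law under $Q$; call its expectation $\kappa_l$. The chain rule gives $\sum_l\kappa_l\le\Lambda$.

For $m\le l\le n$, put $j=l-m$ and write
\[
A_l=\begin{pmatrix}B&U\\V&Z\end{pmatrix},\qquad
\sigma=(gBg^{-1},\,gU,\,Vg^{-1}),
\]
where $B$ is $m\times m$ and $g\in\GL_m(\F)$ is uniform and independent of $A$. The \demph{deficiency} is
\[
\Delta(m,l)=l^2-j^2-H(\sigma\mid Z).
\]
It lies between $0$ and $n^2$, and measures how far $\sigma$ is from being uniform. Our aim is to prove that $\Delta(n-k,n)=o(k^2)$.

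Choose an integer $r\ge2$ with $r=O(\log n)$ and $q\delta^r\le1/(2n)$. Put
\[
t=w^2,\quad d_0=t\lfloor n/w^4\rfloor,\quad d=2rd_0,\quad L=\frac{d-d_0}{t},\quad\theta=\frac{r-1}{rLt}.
\]
Thus $L$ is an integer, $d_0\sim n/w^2$, and $\theta d=1-1/(2r-1)$.

For the next two lemmas, suppose that $m\ge n/2$, $l<n$ and $j\le2k$. Write
\[
A_{l+1}=\begin{pmatrix}B&U&b\\V&Z&*\\b^*&*&*\end{pmatrix},
\]
and let $\zeta$ denote the entries marked $*$. Let $J$ consist of the last $d$ columns of the $m\times m$ identity matrix. Let $Z'$ be the lower right $(d+j)\times(d+j)$ block of $A_l$, which contains $Z$, $VJ$ and $J^{\mathsf T}U$. Put $\tau=(\sigma,Z')$ and
\[
\phi=d(m-j)-H(gJ\mid\tau),\qquad
\phi^*=d(m-j)-H(J^{\mathsf T}g^{-1}\mid\tau).
\]
These measure the predictability of $d$ basis vectors and of their duals.

\begin{lemma}\label{lem:basis}
$\phi+\phi^*\le\Delta(m-d,l)-\Delta(m,l)+2d^2+2$.
\end{lemma}

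\begin{proof}
The pair $\Pi=(gJ,J^{\mathsf T}g^{-1})$ specifies the coset of $g$ modulo $\GL_{m-d}(\F)$, so $H(\Pi)\ge2md-d^2-2$. Write $g=g_0\operatorname{diag}(g',1)$, where $g_0$ is a function of $\Pi$. Then $g'$ is uniform and independent of $(\Pi,A)$. Given $\Pi$ and $Z'$, knowing $\sigma$ is equivalent to knowing the triple $\sigma'$ formed from $g'$ at $(m-d,l)$. Therefore
\begin{align*}
H(\Pi\mid\tau)&=H(\Pi)+H(\sigma'\mid Z')-H(\sigma\mid Z')\\
&\ge H(\Pi)+H(\sigma'\mid Z')-H(\sigma\mid Z)\\
&\ge2d(m-j)-2d^2-2-\Delta(m-d,l)+\Delta(m,l).
\end{align*}
On the other hand, $H(\Pi\mid\tau)\le2d(m-j)-\phi-\phi^*$ by subadditivity.
\end{proof}

The next lemma says that a new column is less predictable than a basis vector. The gain lies in the fact that $\theta<1/d$.

\begin{lemma}\label{lem:column}
Put $e_l=rn/w^2+w^4\kappa_l$. Then
\begin{align*}
m-H(gb\mid\tau,\zeta,b^*g^{-1})&\le\theta\phi+O(e_l),\\
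m-H(b^*g^{-1}\mid\tau,\zeta,gb)&\le\theta\phi^*+O(e_l).
\end{align*}
\end{lemma}

\begin{proof}
By transposition, it suffices to prove the first inequality. Put $\Omega=(g,A_l,\zeta,b^*)$ and $\pi=(\tau,\zeta,b^*g^{-1})$, so that $\pi$ is a function of $\Omega$. Let $b_1,\dots,b_r$ be copies of $b$, conditionally independent given $\Omega$. We compare them with independent copies drawn from $Q$. Given $\Omega$, each has expected relative entropy at most $\kappa_l$.

\emph{Step 1: the sum is nearly uniform.} Under $Q$, the sum $\Sigma=b_1+\dots+b_r$ takes each value with probability at most $q^{-m}(1+q\delta^r)^m\le2q^{-m}$. So by~\eqref{eq:cross},
\[
H(g\Sigma\mid\pi)\ge H(\Sigma\mid\Omega)\ge m-r\kappa_l-1.
\]
Now $rH(gb\mid\pi)\ge H(g\Sigma,gb_1,\dots,gb_{r-1}\mid\pi)$. Expand the right-hand side by the chain rule. In the term for $gb_i$, condition further on $g(b_i+b_r)$ and on every $gb_{i'}$ with $i'\ne i,r$. By symmetry,
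\begin{equation}\label{eq:step1}
rH(gb\mid\pi)\ge m-r\kappa_l-1+(r-1)H(gb_1\mid\tau,S_0),
\end{equation}
where $S_0=(\zeta,b^*g^{-1},g(b_1+b_2),gb_3,\dots,gb_r)$.

\emph{Step 2: splitting the last term.} Put
\[
\Omega'=(\Omega,b_3,\dots,b_r),\qquad y=J^{\mathsf T}b_1,\qquad S=(S_0,\,g(b_1-Jy)).
\]
The vector $Vb_1=(Vg^{-1})(gb_1)$ is a function of $(\tau,gb_1)$. It is also a function of $(\tau,S,y)$, since $\tau$ determines $VJ$. Hence
\begin{equation}\label{eq:step2}
H(gb_1\mid\tau,S_0)\ge H(Vb_1\mid\Omega',b_1+b_2)+h,
\qquad h=H(gJy\mid\tau,S,y).
\end{equation}

\emph{Step 3: the first summand.} By Lemma~\ref{lem:light} and~\eqref{eq:dv}, we have $\E x(V)=O(\Lambda/n)=O(e_l)$. Fix $\Omega'$. By definition of $x(V)$, there is a matrix $V_0$ with $j-x(V)$ rows, all in the row space of $V$, such that no nontrivial combination of its rows is light. Put
\[
R=q^{j-x(V)}\max_zQ(V_0b_1=z\mid b_1+b_2).
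\]
Under $Q$, the coordinates of $b_1$ remain independent given $b_1+b_2$. So Fourier inversion and~\eqref{eq:beta} give $\E_QR\le1+q^j\beta^{\eta m}\le2$. Apply \eqref{eq:cross} and~\eqref{eq:dv}, then average over $\Omega'$:
\begin{equation}\label{eq:step3}
H(Vb_1\mid\Omega',b_1+b_2)\ge j-\E x(V)-4\kappa_l-1=j-O(e_l).
\end{equation}

\emph{Step 4: the second summand.} We will describe $gJ$ using many copies of $gJy$. Put $\omega=(b_1+b_2,\,b_1-Jy)$. Then $(\omega,y)$ is equivalent to $(b_1,b_2)$, and $S$ is a function of $(\Omega',\omega)$.

A \demph{round} consists of sampling $(\Omega',\omega)$ given $(g,A_l)$, and then taking $t$ conditionally independent copies of $y$ given $(\Omega',\omega)$. Perform $L$ rounds, conditionally independently given $(g,A_l)$. This produces $Lt=d-d_0$ vectors in $\F^d$. A round \demph{fails} if one of its vectors lies in the span of the vectors produced before it.

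Fix the earlier rounds, whose vectors span a subspace $W$, and fix $\Omega'$ in the current round. Choose $d_0$ coordinates whose coordinate subspace meets $W$ trivially. Suppose first that $\omega$ and the $t$ vectors are generated from $Q$. Given $\omega$, the probability of a vector lying in any specified coset of $W$ is at most the product of the largest atoms of those $d_0$ coordinates. By~\eqref{eq:beta}, this product has expectation at most $\beta^{d_0}$. So the round fails with probability at most $tq^t\beta^{d_0}\le e^{-cd_0}$.

By the chain rule, the actual law of $\omega$ and the $t$ vectors has expected relative entropy at most $2t\kappa_l$ with respect to the law just considered. By~\eqref{eq:event}, each round therefore fails with probability at most
\[
p=O\bigl((t\kappa_l+1)/d_0\bigr)=O(e_l/n).
\]
If $a$ is the dimension of the span of all $Lt$ vectors, then $\E(Lt-a)\le Ltp$.

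Given $\tau$, describe $gJ$ as follows. First give the value of $S$ in each round, then all the vectors $y$, then all their images $gJy$. Each value of $S$ has entropy at most $(r+2)n$. Each $y$ has entropy at most $d$, and each image has conditional entropy at most $h$. Since $(Vg^{-1})(gJ)$ is known, at most $q^{(d-a)(m-\rk V)}$ possibilities for $gJ$ remain. Thus
\[
H(gJ\mid\tau)\le L(r+2)n+Lt(d+h)+(d-Lt)(m-j)+d\,\E x(V)+nLtp.
\]
The left-hand side is $d(m-j)-\phi$. Dividing by $Lt\ge d/2$, and noting that $rn/t$ and $d$ are $O(e_l)$, we obtain
\[
h\ge m-j-\phi/(Lt)-O(e_l).
\]
Together with \eqref{eq:step1}--\eqref{eq:step3}, this proves the lemma.
\end{proof}

\begin{lemma}\label{lem:deficiency}
$\Delta(n-k,n)=o(k^2)$, uniformly over all $P$ and $Q$ as above.
\end{lemma}

\begin{proof}
Suppose that $m\ge n/2$, $l<n$ and $0\le l-m\le2k$. The mutual information between $\zeta$ and $(g,A_l)$ is at most $\kappa_l$, so
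\[
\Delta(m,l+1)-\Delta(m,l)\le\kappa_l+2m-H(gb,b^*g^{-1}\mid\sigma,Z,\zeta).
\]
The joint entropy here is at least the sum of the two conditional entropies in Lemma~\ref{lem:column}. That lemma and Lemma~\ref{lem:basis} now give
\begin{equation}\label{eq:recursion}
\Delta(m,l+1)\le(1-\theta)\Delta(m,l)+\theta\Delta(m-d,l)+O(e_l).
\end{equation}

We also have a boundary estimate. Lemma~\ref{lem:gamma} and~\eqref{eq:dv} give $\E\gamma(A_m)^2=O(\Lambda)$. Our lower bound on the size of a similarity class then gives
\[
\Delta(m,m)\le n\,\E\gamma(A_m)+2=O(n^2/w^4).
\]

To solve~\eqref{eq:recursion}, run a random walk from $(m,l)=(n-k,n)$. At each step decrease $l$ by $1$, and with probability $\theta$ also decrease $m$ by $d$. After $i$ steps, $l-m=k-i+dN_i$, where $N_i$ is binomial with mean $i\theta$. For $i\le4rk$, this mean is $O(w)$, while $k/d\sim w/(2r)$. By Bernstein's inequality, outside an event of probability at most $4rke^{-cw/r^2}=o(n^{-2})$,
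\[
l-m\le2k-\frac{i}{2r-1}\qquad\text{for all }i\le4rk.
\]
Stop the walk when this inequality fails or when $l=m$. Since $l-m$ decreases by at most $1$ at each step, the walk stops within $4rk$ steps. Until it stops, $m\ge n/2$ and~\eqref{eq:recursion} applies. Using $\Delta\le n^2$ on the exceptional event, we get
\[
\Delta(n-k,n)=O\Bigl(1+\frac{n^2}{w^4}+rk\cdot\frac{rn}{w^2}+w^4\Lambda\Bigr)=O\Bigl(\frac{r^2n^2}{w^3}\Bigr)=o(k^2).\qedhere
\]
\end{proof}

\section{Fourier analysis}

From now on, $A$ is a spread $n\times n$ matrix. We write $\langle\ \rangle$ for uniform averages and $\|\ \|$ for the corresponding $L^2$ norms. Any function on $n\times n$ matrices has an expansion
\[
\Phi(T)=\sum_Y\widehat\Phi(Y)\psi(\tr TY).
\]
If $\Phi$ is a \demph{class function}, meaning that it is invariant under similarity, then so is $\widehat\Phi$.

Put $\rho(Y)=\min_{\lambda\in\F}\rk(Y-\lambda)$. Let $\Phi$ be the indicator function of a set invariant under similarity. Split its expansion as $\Phi_\lo+\Phi_\hi$, where $\Phi_\lo$ contains the terms with $\rho(Y)\le3k$. Both parts are class functions of norm at most $1$.

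\begin{lemma}\label{lem:low}
$\E\Phi_\lo(A)=(1+O(e^{-cn}))\langle\Phi\rangle+O(e^{-cn^2})$, and $\E|\Phi_\lo(A)|^2=O(1)$.
\end{lemma}

\begin{proof}
For $R\in\{3k,6k\}$, put
\[
\nu_R(T)=\sum_{\rho(Y)\le R}\E[\psi(\tr AY)]\,\overline{\chi_Y(T)}.
\]
Every class function $\Psi$ satisfies $\langle\Psi\nu_R\rangle=\sum_{\rho(Y)\le R}\widehat\Psi(Y)\,\E\psi(\tr AY)$. Since $\rho$ is subadditive, it follows that
\[
\E\Phi_\lo(A)=\langle\Phi\nu_{3k}\rangle,\qquad
\E|\Phi_\lo(A)|^2=\langle|\Phi_\lo|^2\nu_{6k}\rangle.
\]

Choose $c_1>0$ with $q^{c_1}\le\alpha^{-1/6}$. We have $|\E\psi(\tr AY)|\le\delta^{\wt Y}$. So if $\gamma(T)\le c_1n$, Lemmas~\ref{lem:weight} and~\ref{lem:char} give
\[
|\nu_R(T)-1|\le q\delta^n+q\sum_{s=1}^{6k}3(s+1)\bigl(nq^{7s}\alpha^{n/3}\bigr)^s=O(e^{-cn}).
\]
By Lemma~\ref{lem:gamma} for the uniform distribution, the other matrices $T$ form a proportion at most $e^{-cn^2}$ of the whole. On them, $\nu_R$ and $\Phi_\lo$ are bounded in absolute value by the number of $Y$ with $\rho(Y)\le6k$, which is $e^{o(n^2)}$. Both claims follow.
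\end{proof}

For the high part, put $m=n-k$ and use the block notation $(B,U,V,Z)$, with $Z$ of size $k\times k$. Define
\[
f(B,U,V)=\E_Z\Phi_\hi(B,U,V,Z),
\]
where $Z$ is distributed as the lower right corner of $A$. Put $x_0=n/w^2$, so that $q^{x_0k}=e^{o(k^2)}$. Let $\mathcal G$ be the set of triples $(B,U,V)$ with $\rk U\ge k-x_0$.

\begin{lemma}\label{lem:high}
There is a constant $c_2>0$ such that $\|f1_{\mathcal G}\|\le q^{-c_2k^2}$.
\end{lemma}

\begin{proof}
For any $k\times m$ matrix $X$, conjugation by $\left(\begin{smallmatrix}1&0\\X&1\end{smallmatrix}\right)$ sends $(B,U,V,Z)$ to $(B',U,V'-ZX,Z+XU)$, where
\[
B'=B-UX,\qquad V'=V+XB-XUX.
\]
The map $(B,V)\mapsto(B',V')$ is a bijection not involving $Z$. Expand $\Phi_\hi$ in the variable $V$ only:
\[
\Phi_\hi(B,U,V,Z)=\sum_\Xi\varphi_{B,U,\Xi}(Z)\,\psi(\tr V\Xi).
\]
For each $U$, averaging over uniform $X$ and applying Parseval's identity gives
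\begin{equation}\label{eq:parseval}
\langle|f|^2\rangle_{B,V}=\Bigl\langle\sum_\Xi\|\mathcal K_{U,\Xi}\,\varphi_{B,U,\Xi}\|^2\Bigr\rangle_B,
\end{equation}
where
\[
(\mathcal K_{U,\Xi}\varphi)(X)=\E_Z\,\varphi(Z+XU)\,\psi(-\tr ZX\Xi).
\]
We assume that $\rk U\ge k-x_0$. Then $XU$ is uniform on a subspace of index at most $q^{x_0k}$, so $\mathcal K_{U,\Xi}$ has norm at most $q^{x_0k/2}$.

\emph{The terms with $\rk\Xi<k/2$.} By Parseval, their total mass $\sum_\Xi\langle\|\varphi_{B,U,\Xi}\|^2\rangle_{B,U}$ is the sum of $|\widehat{\Phi_\hi}(Y)|^2$ over those $Y$ whose upper right block has rank less than $k/2$. We show that such $Y$ form a proportion at most $e^{-ck^2}$ of each similarity class with $\rho>3k$.

For a random conjugate of $Y$, the rank of this block is distributed as $\dim(W+YW)-k$, where $W$ is a uniform $k$-dimensional subspace. Choose a basis $v_1,\dots,v_k$ of $W$ one vector at a time. If $v_i$ and $Yv_i$ are dependent modulo the span of the earlier vectors and their images, then that span contains $v_i$ or some $(Y-\lambda)v_i$. This has conditional probability at most $2(q^{2k-n}+q^{1-k})\le4q^{1-k}$. For the rank to be less than $k/2$, it must happen at least $k/4$ times, which has probability at most $e^{-ck^2}$. So these terms contribute at most $e^{-ck^2}$ to $\|f1_{\mathcal G}\|^2$.

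\emph{The terms with $\rk\Xi\ge k/2$.} It remains to show that for these, $\mathcal K_{U,\Xi}$ has norm at most $e^{-ck^2}$. Change at most $x_0$ columns of $U$ to obtain an injective matrix $U_1$. Any two subspaces of equal dimension have a common complement, so $U_1$ has a left inverse $U^+$ that is injective on $\im\Xi$. Put $\Theta=U^+\Xi$, which has rank at least $k/2$.

Partition the $k$ indices into sets $I$ and $I'$, with $|I'|=\lfloor k/8\rfloor$. Write $Z=Z_0+Z_1+Z_2$, where $Z_1$ is the $I'\times I$ block and $Z_2$ is the $I\times I'$ block. The bilinear form $\tr Z_2Z_1\Theta$ is a direct sum of $|I'|$ copies of the $I\times I$ block of $\Theta$. Its rank is therefore at least $|I'|(k/2-2|I'|)\ge k^2/40$.

Take a function $h(X)$ of norm $1$, and condition on $Z_0$. In the average $\langle h\cdot\mathcal K_{U,\Xi}\varphi\rangle$, substitute $X-Z_1U^+$ for $X$. The argument of $\varphi$ becomes $Z_0+N+Z_2+XU$, where $N=Z_1U^+(U_1-U)$ takes at most $q^{x_0k}$ values. The phase becomes $\psi(\tr Z_2Z_1\Theta)$, multiplied by a function of $(X,Z_1)$ and a function of $(X,Z_2)$. Splitting according to the value of $N$, we obtain at most $q^{x_0k}$ terms of the form
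\[
\bigl\langle\E\,u_X(Z_1)\,v_X(Z_2)\,\psi(\tr Z_2Z_1\Theta)\bigr\rangle_X,
\]
with $|u_X(Z_1)|\le|h(X-Z_1U^+)|$ and $|v_X(Z_2)|=|\varphi(Z_0+N+Z_2+XU)|$. By Lemma~\ref{lem:bilinear} and then Cauchy--Schwarz in $X$, each has absolute value at most $e^{-ck^2}q^{x_0k/2}\|\varphi\|$. This gives the required bound on the norm, and the lemma follows from~\eqref{eq:parseval}.
\end{proof}

\section{The proof}

\begin{thm}\label{thm:main}
Let $q$ be a prime power, $0<\delta<1$ and $\varepsilon>0$. There is a constant $c>0$ with the following property. Let $A$ be an $n\times n$ matrix over $\F_q$ with independent entries, each satisfying $|\E\psi(yA_{ij})|\le\delta$ for all $y\ne0$. Then for every set $\mathcal S$ of matrices invariant under similarity,
\[
\PP(A\in\mathcal S)=\bigl(1+O(e^{-cn})\bigr)\frac{|\mathcal S|}{q^{n^2}}+O\bigl(\exp(-n^{2-\varepsilon})\bigr).
\]
The constant $c$ and the implied constants depend only on $q$, $\delta$ and $\varepsilon$. In particular,
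\[
\PP(A\text{ is nilpotent})=\bigl(1+O(e^{-cn})\bigr)q^{-n}.
\]
\end{thm}

\begin{proof}
We may assume that $n$ is large. Let $\Phi$ be the indicator function of $\mathcal S$, and keep the notation of the previous section. The triple $\sigma=(gBg^{-1},gU,Vg^{-1})$ has a density with respect to the uniform distribution, and this density is invariant under $\GL_m(\F)$. Call a triple \demph{heavy} if the density there exceeds $q^{c_2k^2/2}$. The heavy triples form a proportion at most $q^{-c_2k^2/2}$ of the whole.

We claim that $(B,U,V)$ is heavy with probability less than $q^{-\Lambda}$. Otherwise, let $P$ be the law of $A$ conditioned on this event. Its relative entropy with respect to the original law is at most $\Lambda$. Under $P$, the triple $\sigma$ is always heavy, so $\Delta(n-k,n)\ge c_2k^2/2$. This contradicts Lemma~\ref{lem:deficiency}.

Let $\mathcal B$ be the event that $(B,U,V)$ is heavy or lies outside $\mathcal G$. By the claim and Lemma~\ref{lem:light} applied to $U^{\mathsf T}$,
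\[
\PP(\mathcal B)\le q^{-\Lambda}+e^{-cx_0n}\le2q^{-\Lambda}.
\]
The corner $Z$ is independent of $(B,U,V)$, and both $f$ and $\mathcal G$ are invariant under $\GL_m(\F)$. So Lemma~\ref{lem:high} gives
\[
\bigl|\E[\Phi_\hi(A)1_{\mathcal B^c}]\bigr|\le q^{c_2k^2/2}\,\|f1_{\mathcal G}\|\le q^{-c_2k^2/2}.
\]
On $\mathcal B$, we use $|\Phi_\hi|\le1+|\Phi_\lo|$. By Cauchy--Schwarz and Lemma~\ref{lem:low},
\[
\bigl|\E[\Phi_\hi(A)1_{\mathcal B}]\bigr|=O(q^{-\Lambda/2}).
\]
Both bounds are $O(\exp(-n^{2-\varepsilon}))$. Adding the estimate for $\E\Phi_\lo(A)$ from Lemma~\ref{lem:low} proves the first statement. For the second, take $\varepsilon=1/2$ and use the fact that there are $q^{n^2-n}$ nilpotent matrices~\cite{FH}.
\end{proof}

\paragraph{Remarks}
Nothing is special about the polynomial $t^n$. Put $F(q,n)=\prod_{i=1}^n(1-q^{-i})$. Let $f=\prod f_i^{n_i}$ be monic of degree $n$, where the $f_i$ are distinct monic irreducibles of degrees $d_i$. By~\cite{Re,Ge}, exactly $q^{n^2-n}F(q,n)/\prod F(q^{d_i},n_i)$ matrices have characteristic polynomial $f$. Hence, uniformly in $f$,
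\[
\PP\bigl(\det(t-A)=f\bigr)=\bigl(1+O(e^{-cn})\bigr)\,q^{-n}\,\frac{F(q,n)}{\prod_iF(q^{d_i},n_i)}.
\]
The theorem also shows that the entire rational canonical form of $A$ is within $O(e^{-cn})$, in total variation, of that of a uniform matrix.

For identically distributed entries with a fixed law, the hypothesis is necessary for the first statement of the theorem. If the entries are confined to a coset of a proper additive subgroup, then so is the trace. The shape of the errors is also nearly best possible. Over $\F_2$, let each entry vanish with probability $(1+\delta)/2$. Then $\PP(\tr A=0)=(1+\delta^n)/2$, so the relative error can be of exponential order. Taking $\mathcal S=\{0\}$ shows that the additive error can be as large as $e^{-Cn^2}$ for a constant $C$.

Unlike the uniform formula, the result is necessarily asymptotic, as the case $n=1$ already shows. We do not know the best value of $c$ for nilpotence.

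\end{document}
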